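\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\hc}{\mathcal{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\mnk}{O_q(\mathcal{M}_{m,n}(\K))}
\newcommand{\yia}{Y_{i,\alpha}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\newcommand{\preuve}{\noindent\underline{\textit{Proof :}} }
\newcommand{\fin}{\hfill$\blacksquare$\medskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{obs}[theo]{Observation}
\newtheorem{defi}[theo]{Definition}
\newtheorem{notas}[theo]{Notations}
\newtheorem{rem}[theo]{Remark}

\title{Rank $t$ primes in quantum matrices: enumeration and topology.}
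\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that $q$ is a nonzero element of a field $\K$ and is not a root of unity. Launois has shown that $O_q(\mathcal{M}_n(\K))$ has $(t!)^2S(n+1,t+1)^2$ torus-invariant primes of rank $t$. We determine the whole space of rank $t$ primes of $\mnk$, invariant or not. We count its strata of each dimension, and we give an explicit rule, of the form conjectured by Brown and Goodearl, for all inclusions between primes. If $\K$ has characteristic zero and contains a square root of $q$, we also construct a rank-preserving homeomorphism from the prime spectrum onto the Poisson prime spectrum of the semiclassical limit. This proves a conjecture of Goodearl for quantum matrices, quantum $GL_n$ and quantum $SL_n$ of every size. The main tool is the dual canonical basis.
\end{abstract}

\section{Introduction.}

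Let $\K$ be a field, let $q\in\K^*$ be an element which is not a root of unity, and let $R=\mnk$ be the algebra of $m\times n$ quantum matrices. The torus $\hc=(\K^*)^{m+n}$ acts on $R$ by rescaling the rows and the columns of the matrix of generators. A prime ideal has \textbf{rank $t$} if $t$ is the largest size of a quantum minor that it does not contain. We write $\Spec^{[t]}(R)$ for the space of rank $t$ primes.

By the work of Goodearl and Letzter \cite{GL}, $\Spec^{[t]}(R)$ is a finite disjoint union of strata, one for each $\hc$-invariant prime of rank $t$, and every stratum is homeomorphic to the spectrum of a Laurent polynomial ring. For $m=n$, Goodearl and Lenagan \cite{GLen} found that the number of these strata is a square, and Launois \cite{L1} proved that it equals $(t!)^2S(n+1,t+1)^2$, where $S$ denotes the Stirling numbers of the second kind. Later, Launois \cite{L2} related the poset of $\hc$-primes to the Bruhat order, and Bell, Casteels and Launois \cite{BCL} counted the strata of a given dimension, without regard to rank.

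Much less is known about the way in which the strata are glued. Brown and Goodearl \cite{BG} have conjectured that the gluing is governed by homomorphisms between certain central subalgebras, and have checked this for quantum $GL_2$, $SL_3$ and $\mathcal{M}_2$. Following the work of Hodges and Levasseur \cite{HL}, Goodearl has conjectured that, over an algebraically closed field of characteristic zero, the prime and primitive spectra of a generic quantized coordinate ring are homeomorphic to the Poisson prime and Poisson primitive spectra of its semiclassical limit (See \cite{G3}, Conjecture 9.1). This has been proved for quantum affine spaces and toric varieties \cite{GL2}, for $SL_2$ and $GL_2$ \cite{G3}, and for $SL_3$ by Fryer \cite{F}. A general approach through cluster algebras was announced in the preprint \cite{Zw}, but the later papers \cite{BG,F,LV} treat the gluing problem as open.

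The purpose of this paper is to determine the topological space $\Spec^{[t]}(R)$ for all $m$, $n$ and $t$. First (See Theorem \ref{count}), the number $h_{t,d}$ of its strata of dimension $d$ is given by
\begin{equation}\label{main}
\sum_d h_{t,d}\,s^d=\sum_{k=0}^t\binom{\frac{s-1}{2}+t-k}{t-k}\binom{\frac{s-3}{2}+k}{k}\,c_k(m,t)\,c_k(n,t),
\end{equation}
where $c_k(n,t)=\sum_{j=0}^t(-1)^{t-j}\binom tj(j+1-k)^n$. The theorem of \cite{L1} is the case $m=n$, $s=1$. Next (See Theorem \ref{glue}), we describe all inclusions between primes. The rule is the one predicted by Brown and Goodearl, and we compute the central subalgebras that it involves. Finally (See Theorem \ref{homeo} and Corollary \ref{goodearl}), if $\K$ has characteristic zero and contains a square root of $q$, we show that a single linear isomorphism $R\to O(\mathcal{M}_{m,n}(\K))$ carries the rank $t$ primes onto the rank $t$ Poisson primes, for every $t$. Goodearl's conjecture follows for quantum matrices, quantum determinantal rings, quantum $GL_n$ and quantum $SL_n$. We do not treat other quantized coordinate rings.

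Formula (\ref{main}) is obtained by keeping track of the rank in the argument of \cite{BCL}. The other results rest on the dual canonical basis. In Section 2 we show that every $\hc$-prime is spanned by a part of this basis which does not depend on $q$. In Section 3 we show that the central monomials attached to a stratum permute the basis, again independently of $q$.

Several ingredients have precedents. The compatibility of canonical bases with Demazure modules is due to Kashiwara \cite{Ka}; see Lam \cite{Lam} for positroid ideals. Proposition \ref{key} is a version of the multiplicative property of extremal minors (See Kimura \cite{Ki}). The module in the proof of Proposition \ref{mult} is of Soibelman's type, and the link between such modules and PBW bases appears in \cite{KOY}. The minors of Section 2.2 and their separation property appear in the work of Casteels, Fryer and Yakimov \cite{CF,FY}. We prove these facts directly in the form that we need.

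\section{$\hc$-invariant prime ideals in $\mnk$.}

The following conventions allow us to treat the quantum and Poisson cases together.
\begin{itemize}
\item $\bq$ is an indeterminate, $\hat\bq=\bq-\bq^{-1}$ and $\mathbb{A}=\K[\bq^{\pm1}]$. A matrix is \textbf{$\bq$-quantum} if each of its $2\times2$ submatrices $\left(\begin{smallmatrix}x&y\\z&u\end{smallmatrix}\right)$ satisfies
$$xy=\bq yx,\quad xz=\bq zx,\quad yu=\bq uy,\quad zu=\bq uz,\quad yz=zy,\quad xu-ux=\hat\bq yz.$$
$\bR$ is the $\mathbb{A}$-algebra generated by the entries of a generic $m\times n$ $\bq$-quantum matrix $(\yia)$.

\item A \textbf{box} is a position $p=(i,\alpha)$, and $E_p$ is the corresponding matrix unit. For an \textbf{exponent} $a\in\mathcal{M}_{m,n}(\mathbb{N})$, we set $y^a=\prod_pY_p^{a_p}$, the boxes being taken in lexicographic order. The $y^a$ form an $\mathbb{A}$-basis of $\bR$. For the lexicographic order on exponents, the leading term of $y^ay^c$ is a power of $\bq$ times $y^{a+c}$.

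\item From now on $q\in\K^*$ is \textbf{admissible}: either $q$ is not a root of unity, or $q=1$ and $\K$ has characteristic zero. We set $R=R_q=\bR/(\bq-q)\bR$. The bracket $\{x,y\}=(xy-yx)/(\bq-1)$ of $\bR$ passes to $R$. For $q=1$ it is the standard Poisson bracket of $O(\mathcal{M}_{m,n}(\K))$. \textbf{When $q=1$, all ideals, including prime ideals, are required to be Poisson, and ``central'' means Poisson central.}

\item $\E$ is the set of the $m+n$ \textbf{lines}, that is, rows and columns. The lattice $\Z^\E$ has basis $(\varepsilon_e)$ and the standard scalar product. We grade $\bR$ and $R$ by letting $\wt Y_p=\wt E_p$ be the sum of the $\varepsilon_e$ over the two lines through $p$. Since $\K$ is infinite, the $\hc$-invariant ideals are the graded ones.

\item The largest graded ideal contained in a prime is prime, and the primes minimal over a graded ideal are graded. In a noetherian Poisson algebra of characteristic zero, the ordinary primes minimal over a Poisson ideal are Poisson, so that primeness of a Poisson ideal can be tested on products of Poisson ideals (See \cite{BGbook}, Part II, and \cite{G2}).

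\item $[I|\Lambda]$ is the quantum minor with rows $I$ and columns $\Lambda$, and $[\emptyset|\emptyset]=1$. List these sets in \emph{decreasing} order, $i_1>i_2>\cdots$ and $\alpha_1>\alpha_2>\cdots$. We write $[I|\Lambda]\le[I'|\Lambda']$ if $|I|\le|I'|$ and if $i_k\le i'_k$ and $\alpha_k\le\alpha'_k$ for all $k\le|I|$.
\end{itemize}

\subsection{Cauchon diagrams and description of $\hc$-$\Spec(R)$.}

Let $W$ be the set of \textbf{Cauchon diagrams}: these are the colourings of the boxes in black and white in which no black box has both a white box to its left and a white box above it. For $w\in W$, let $\mathbf{T}_w$ be the quantum torus over $\mathbb{A}$ with a generator $t_p^{\pm1}$ for each white box $p$. Here $t_pt_{p'}=\bq t_{p'}t_p$ if $p$ precedes $p'$ in a line, and generators in no common line commute. Let $T_w$ be its specialization at $q$.

A \textbf{path} enters the grid at the right end of a row, moves leftwards and downwards, turns only in white boxes, and leaves at the bottom of a column. If its turns are $p_1,\dots,p_{2k+1}$, its \textbf{value} is $t_{p_1}t_{p_2}^{-1}\cdots t_{p_{2k+1}}$. Two paths with no common white box have no common box at all. Indeed, by the Cauchon condition, two paths through the same black box cross it in the same direction, and then they share the nearest white box to its left or above it.

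\begin{prop}[See \cite{Cau,C1,C2,GLL}]\label{paths}
\begin{enumerate}
\item There is an algebra homomorphism $\phi_w:\bR\to\mathbf{T}_w$ sending $\yia$ to the sum of the values of the paths from row $i$ to column $\alpha$. It sends $[I|\Lambda]$ to the sum, over all families of disjoint paths joining each $i_k$ to $\alpha_k$, of the products of their values.
\item Let $J_w$ be the kernel of the induced map $R\to T_w$. Then $w\mapsto J_w$ is a bijection from $W$ onto the set $\hc$-$\Spec(R)$ of $\hc$-primes.
\end{enumerate}
\end{prop}

Part 1 is due to Casteels, who also shows that the matrix $(\phi_w(\yia))$ is the output of the restoration algorithm. With this identification, part 2 is Cauchon's theorem if $q\ne1$, and it is proved in \cite{GLL} if $q=1$ and $\K=\mathbb{C}$. The other fields of characteristic zero follow, since the $J_w$ are defined over $\mathbb{Q}$ when $q=1$. Indeed, an $\hc$-prime is defined over a finitely generated subfield, which embeds in $\mathbb{C}$. Over $\mathbb{C}$ it gives a radical graded Poisson ideal, hence an intersection of ideals $J_w$. So it is such an intersection over $\K$ and, being prime, it is one of the $J_w$.

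Note that all $\hc$-primes are completely prime. Moreover, if $p$ is white, $\phi_w(Y_p)-t_p$ only involves boxes which come after $p$. Hence $R/J_w$ and $T_w$ have the same skew-field of fractions.

The \textbf{pipe} of a line $e$ starts at the right or bottom end of $e$, moves leftwards and upwards, and turns exactly in the white boxes that it meets. It leaves the grid along a line $\tau_w(e)$. Let $\Gamma_w$ be the group of the integer matrices $\eta$, supported on the white boxes, such that the monomial $t^\eta$ is central in $T_w$. This means that, at each white box, the sum of the entries of $\eta$ above it and to its left equals the sum of the entries below it and to its right.

\begin{prop}[See \cite{BCL}, Sections 3--5]\label{pipes}
The map $w\mapsto\tau_w$ is a bijection from $W$ onto the set of the permutations $\tau$ of $\E$ such that $\tau(e)\le e$ whenever $e$ and $\tau(e)$ are parallel. The rank of $\Gamma_w$ is the number of cycles of even length of $\tau_w$.
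\end{prop}

\subsection{Extremal quantum minors of an $\hc$-prime.}

Fix $w\in W$. By the Cauchon condition, the set of white boxes is closed under componentwise maximum.

\begin{notas}\rm
\begin{itemize}
\item The \textbf{chain} of the rectangle $[1,i]\times[1,\alpha]$ consists of its greatest white box $p_1$, then the greatest white box $p_2$ strictly north-west of $p_1$, and so on as long as possible. It may be empty. We set $\chi(i,\alpha)=\sum_kE_{p_k}$.
\item The \textbf{band} $F_e$ is the rectangle formed by the line $e$ and the parallel lines which precede it. We write $\chi_e$ for the matrix $\chi$ of this rectangle, and $\Delta_e=\Delta_e^w$ for the quantum minor whose diagonal is its chain.
\item We set $d_e(a)=\sum_{p\in F_e}a_p$. This is a linear function of $\wt a$, so $d_e(x)$ makes sense for every homogeneous element $x$.
\end{itemize}
\end{notas}

\begin{prop}\label{extremal}
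$\phi_w(\Delta_e)=t^{\chi_e}$, and $\phi_w(\Delta)=0$ for every quantum minor $\Delta$ of $F_e$ with $\Delta\not\le\Delta_e$.
\end{prop}
\preuve Consider disjoint paths $\pi_k$ from $i_k$ to $\alpha_k$, where $[I|\Lambda]$ is a minor of $F_e$. The first or the last turn of $\pi_1$ is a white box $p'_1$ of $F_e$. Suppose that a box $p'_k$ of $\pi_k$ has been chosen. The path $\pi_{k+1}$ runs to the north-west of $\pi_k$, so it meets the quadrant strictly north-west of $p'_k$. It enters this quadrant moving leftwards and leaves it moving downwards, so it turns there, in a white box $p'_{k+1}$.

By induction, the box $p_k$ of the chain of $F_e$ exists, and $(i_k,\alpha_k)\le p'_k\le p_k$ componentwise. Hence $[I|\Lambda]\le\Delta_e$. If equality holds, $\pi_k$ passes through $(i_k,\alpha_k)=p_k$, and so this box is its only turn. These one-turn paths are indeed disjoint, and Proposition \ref{paths} gives the result. \fin

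Let $\zeta_e=E_{r_1}-E_{r_2}+E_{r_3}-\cdots$, where $r_1,r_2,\dots$ are the turns of the pipe of $e$. Let $e^-$ and $e^+$ be the parallel lines just before and just after $e$. A symbol indexed by a nonexistent line is zero.

\begin{lem}\label{zigzag}
\begin{enumerate}
\item $\zeta_e=\chi_e-\chi_{e^-}$.
\item The family $(\Delta^w_e)_{e\in\E}$ determines $w$.
\item The rank of $J_w$ is the number of columns sent to rows by $\tau_w$.
\item If $\eta\in\Gamma_w$ has weight $\ell$, then $2\eta=\sum_e(\ell_e-\ell_{e^+})\chi_e$. Moreover $\eta\in\sum_e\Z\chi_e$.
\end{enumerate}
\end{lem}
\preuve 1. Place $\chi(i,\alpha)$ at the south-east corner of the box $(i,\alpha)$, and $0$ along the top and left borders. Label each side of a box by the value at its right or lower end minus the value at its other end. If $p=(i,\alpha)$ is white, then $\chi(i,\alpha)=E_p+\chi(i-1,\alpha-1)$. So the bottom and left labels of $p$ add up to $E_p$, and so do the right and top labels. If $p$ is black, the last row or the last column of $[1,i]\times[1,\alpha]$ is black, and so opposite sides of $p$ have the same label. It remains to follow the pipe of $e$, whose first side is labelled $\chi_e-\chi_{e^-}$ and whose last side is labelled $0$.

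2. The weight of $\zeta_e$ is $\varepsilon_e-\varepsilon_{\tau_w(e)}$ if $e$ and $\tau_w(e)$ are parallel, and $\varepsilon_e+\varepsilon_{\tau_w(e)}$ otherwise. So the $\chi_e$ determine $\tau_w$, hence $w$.

3. By Proposition \ref{extremal} and part 1, the rank is the sum of the entries of $\chi(m,n)=\sum_{e\text{ column}}\zeta_e$. A column $e$ contributes $1$ if $\tau_w(e)$ is a row, and $0$ otherwise.

4. Each side of a box cuts a line in two. Label it now by the sum of the entries of $\eta$ before the cut minus the sum of those after the cut. The first side of the pipe of $e$ is labelled $\ell_e$. The label along a pipe is unchanged in a black box and, since $\eta\in\Gamma_w$, it changes sign in a white box. The bottom and right labels of a white box $p$ add up to $2\eta_p$. Hence $2\eta=\sum_e\ell_e\zeta_e$, which is the first claim.

Set $\sigma_e=1$ for columns, $\sigma_e=-1$ for rows, and $f_e=\sigma_e\ell_e/2$. The entry of $\sigma_e\zeta_e$ at a white box is $1$ if the pipe of $e$ enters it from below, $-1$ if it enters from the right, and $0$ otherwise. So $\eta_p=f_e-f_{e'}$, where $e$ and $e'$ label the two pipes through $p$. As $\eta_p$ is an integer, it also equals $\lfloor f_e\rfloor-\lfloor f_{e'}\rfloor$. Thus $\eta=\sum_e\lfloor f_e\rfloor\sigma_e\zeta_e$. \fin

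\subsection{Multiplication by a quantum minor.}

In this section we fix a line $e$ and an arbitrary quantum minor $\Delta=[I|\Lambda]$ of $F_e$.

\begin{lem}\label{comm}
Modulo the ideal of $\bR$ generated by the minors of $F_e$ greater than $\Delta$, every homogeneous $x$ satisfies
$$x\Delta\equiv\bq^{2d_e(x)-(\wt\Delta,\wt x)}\Delta x.$$
\end{lem}
\preuve We may take $x=\yia$ and, by transposition, assume that $e$ is a column. Write $1_I$ for the indicator function of $I$. The standard commutation relation between a generator and a minor (See \cite{G1}, Section 3) reads
$$\bq^{1_I(i)}\yia\Delta+\hat\bq S_1=\bq^{1_\Lambda(\alpha)}\Delta\yia+\hat\bq S_2.$$
Here $S_1=0$ if $i\in I$, $S_2=0$ if $\alpha\in\Lambda$, and otherwise
\begin{align*}
S_1&=\sum_{j\in I,\ j<i}(-\bq)^{-|I\cap\,]j,i[\,|}\,Y_{j,\alpha}\,[I-j+i\,|\,\Lambda],\\
S_2&=\sum_{\beta\in\Lambda,\ \beta>\alpha}(-\bq)^{-|\Lambda\cap\,]\alpha,\beta[\,|}\,[I\,|\,\Lambda-\beta+\alpha]\,Y_{i,\beta}.
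\end{align*}
We always have $S_1\equiv0$. If $\alpha\in\Lambda$ or $\alpha>e$, then $S_2=0$ and the claim follows. Otherwise we use the Laplace expansion (See \cite{PW}, Chapter 4), by which
$$\sum_{\beta\in\Lambda+\alpha}(-\bq)^{|\{\gamma\in\Lambda+\alpha\,:\,\gamma>\beta\}|}\,[I\,|\,\Lambda+\alpha-\beta]\,Y_{i,\beta}$$
is zero or a multiple of $[I+i\,|\,\Lambda+\alpha]$. This last minor and the minors in the terms with $\beta<\alpha$ are minors of $F_e$ greater than $\Delta$. Hence $\Delta\yia-\bq^{-1}S_2\equiv0$, and so $\bq^{1_I(i)}\yia\Delta\equiv(1+\bq\hat\bq)\Delta\yia=\bq^2\Delta\yia$. \fin

\begin{notas}\rm
Set $Y^a=\bq^{\sum_p\binom{a_p}{2}}y^a$, and let $\mathcal{L}$ be the $\K[\bq]$-span of the $Y^a$. Let $\Theta$ be the linear operator given on homogeneous elements by $\Theta(x)=\bq^{d_e(x)}\Delta x$. A basis vector indexed by an undefined exponent is read as zero.
\end{notas}

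\begin{prop}\label{mult}
There is an injective, partially defined map $\theta$ on exponents such that $\Theta(Y^a)\in Y^{\theta(a)}+\bq\mathcal{L}$ for all $a$. Whether an exponent lies in the image of $\theta$ depends only on its support. If $\theta(a)$ is defined, then $\theta^N(Na)=N\theta(a)$ for all $N\ge1$.
\end{prop}
\preuve For each box $p$, define linear operators on $\bR$ by
$$U_py^a=y^{a+E_p},\qquad K_py^a=\bq^{-a_p}y^a,\qquad D_py^a=(\bq^{1-2a_p}-\bq)y^{a-E_p}.$$
A direct check shows that $\left(\begin{smallmatrix}U_p&K_p\\K_p&D_p\end{smallmatrix}\right)$ is $\bq$-quantum, with quantum determinant $U_pD_p-\bq K_p^2=-\bq$. For $p=(i,\alpha)$, let $M_p$ be the identity matrix of size $m+n$ with this block placed in the rows and columns $i+\alpha-1$ and $i+\alpha$. The $M_p$ are $\bq$-quantum, and entries of different $M_p$ commute. So the product
$$M=(M_{m,1}\cdots M_{m,n})\cdots(M_{1,1}\cdots M_{1,n})$$
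is $\bq$-quantum, and its minors are given by the quantum Cauchy--Binet formula (See \cite{PW}).

Think of the columns of the block as the top and right sides of $p$, and of its rows as the left and bottom sides. For $i\le m$ and $\alpha\le n$, the $(i,\alpha)$ entry of $M$ is then a sum over the routes going down and left from the top of column $\alpha$ to the left end of row $i$. A route picks up $K_p$ when it crosses $p$ straight, $U_p$ when it goes from the top to the left of $p$, and $D_p$ when it goes from the right to the bottom.

Suppose that $a$ vanishes on the boxes which come before $(i,\alpha)$. Then every route involving some $D_p$ kills $y^a$, and the remaining route sends $y^a$ to $y^{a+E_{i,\alpha}}$. Hence, in the representation of $\bR$ defined by the upper left $m\times n$ block of $M$, the element $y^a$ sends $1$ to $y^a$. This representation is therefore left multiplication.

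By the Cauchy--Binet formula, left multiplication by $\Delta$ is a sum over \textbf{configurations}. A configuration marks some sides of boxes, so that each box is in one of the states listed below, and so that the marked sides on the border are the tops of the columns in $\Lambda$ and the left ends of the rows in $I$. Its contribution is a product of one operator for each box, namely $1$, $K_p$, $U_p$, $D_p$ or $-\bq$. After multiplication by $\bq^{a_p}$, these operators act on $Y^a$ as follows.
$$\begin{array}{l|l}
\text{marked sides of }p&\text{image of }Y^a\\\hline
\text{none}&\bq^{a_p}Y^a\\
\text{two opposite sides}&Y^a\\
\text{top and left}&Y^{a+E_p}\\
\text{right and bottom}&(1-\bq^{2a_p})Y^{a-E_p}\\
\text{all four}&-\bq^{a_p+1}Y^a
\end{array}$$
Since routes go down and left, the boxes outside $F_e$ have no marked side. As $\bq^{d_e(a)}=\prod_{p\in F_e}\bq^{a_p}$, we get $\Theta(Y^a)\in\mathcal{L}$. A configuration survives modulo $\bq\mathcal{L}$, with coefficient $1$, exactly when no box has four marked sides, $a_p=0$ at the unmarked boxes of $F_e$, and $a_p>0$ at the boxes marked ``right and bottom''.

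Under these conditions, the state of a box of $F_e$ is determined by its top side, its left side and $a_p$. So at most one configuration survives. Let $\theta(a)$ be the exponent $c$ that it produces. In terms of $c$, the conditions on $a$ say that $c_p=0$ at the unmarked boxes of $F_e$ and $c_p>0$ at the boxes marked ``top and left''. They only involve the support of $c$. They also determine the state of a box from its bottom side, its right side and $c_p$, so $\theta$ is injective. Finally, the configuration which survives for $a$ also survives for $(N-k)a+k\theta(a)$ when $0\le k<N$. This proves the last claim. \fin

\subsection{$\hc$-primes and the dual canonical basis.}

Let $x\mapsto\bar x$ be the $\K$-algebra anti-automorphism of $\bR$ which fixes the $Y_p$ and inverts $\bq$. It fixes the quantum minors, by their expansion along the rows taken in reverse order. For $\mu\in\Z^\E$ set $\nu(\mu)=\sum_e\binom{\mu_e}{2}$, so that
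\begin{equation}\label{nu}
\nu(\mu+\mu')=\nu(\mu)+\nu(\mu')+(\mu,\mu').
\end{equation}
Define an involution $\psi$ by $\psi(x)=\bq^{\nu(\wt x)}\bar x$ for homogeneous $x$. It fixes the quantum minors, and $\psi(xy)=\bq^{(\wt x,\wt y)}\psi(y)\psi(x)$.

The number of pairs of factors of $y^a$ lying in distinct boxes of a common line is $\nu(\wt a)-2\sum_p\binom{a_p}{2}$. It follows that $\psi(Y^a)$ has leading term $Y^a$. By Lusztig's lemma (See \cite{Lu}, 24.2.1), applied over $\Z[\bq^{\pm1}]$ in each weight space, there is a unique $\psi$-fixed element $b_a\in Y^a+\bq\mathcal{L}$, and its leading term is $Y^a$. The $b_a$ form a basis of $\mathcal{L}$, of $\bR$ and of every $R_q$. Up to normalization, this is the \textbf{dual canonical basis}. Each quantum minor is one of the $b_a$, since it is congruent to its diagonal term modulo $\bq\mathcal{L}$.

\begin{defi}\rm
An ideal $\fa$ of $\bR$ is \textbf{based} if there is a set $\Sigma(\fa)$ of exponents, stable under multiplication by positive integers, such that $\fa$ is spanned by the $b_a$ with $a\notin\Sigma(\fa)$.
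\end{defi}

As $\bR/\fa$ is then free over $\mathbb{A}$, a based ideal is stable under the bracket. So it specializes to a graded ideal of $R$, which we denote by the same letter.

\begin{obs}\label{reduced}
If $\fa$ is based, then its specialization is an intersection of $\hc$-primes.
\end{obs}
\preuve Let $x\in R$ be a nonzero combination of the $b_a$ with $a\in\Sigma(\fa)$. The leading exponent of $x^N$ is $N$ times that of $x$, so it lies in $\Sigma(\fa)$, and $x^N\notin\fa$. Thus $\fa$ is semiprime, and it is the intersection of the primes minimal over it. \fin

\begin{prop}\label{key}
Let $\Delta$ be a quantum minor of $F_e$, and let $\fa$ be a based ideal containing all the minors of $F_e$ greater than $\Delta$. Then $\Theta(b_a)\equiv b_{\theta(a)}$ modulo $\fa$ for every $a$, and $\fa+\Delta\bR$ is a based ideal.
\end{prop}
\preuve By Proposition \ref{mult}, $\Theta(b_a)=\sum_cf_cb_c$ with $f_c\in\K[\bq]$, where $f_c(0)$ is $1$ if $c=\theta(a)$ and $0$ otherwise. By Lemma \ref{comm},
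$$\psi(\Theta(b_a))=\bq^{-d_e(a)+(\wt\Delta,\wt a)}\,b_a\Delta\equiv\Theta(b_a)\pmod\fa.$$
So $f_c(\bq)=f_c(\bq^{-1})$ for $c\in\Sigma(\fa)$, and these polynomials are constant. This proves the congruence. By Lemma \ref{comm} again, $\fa+\Delta\bR$ is a two-sided ideal. It is spanned by $\fa$ and the $b_{\theta(a)}$, and the set $\Sigma(\fa)\setminus\mathrm{Im}\,\theta$ is stable under multiplication by positive integers by Proposition \ref{mult}. \fin

For $w\in W$, we write $\Theta_e$ and $\theta_e$ for the maps attached to the minor $\Delta_e=\Delta^w_e$ of $F_e$.

\begin{theo}\label{based}
Let $w\in W$. There is a based ideal of $\bR$ which specializes to $J_w$ for every admissible $q$. Every $\hc$-prime which strictly contains $J_w$ contains one of the $\Delta^w_e$.
\end{theo}
\preuve Let $\fa_w$ be the ideal of $\bR$ generated, for all $e$, by the minors $\Delta$ of $F_e$ with $\Delta\not\le\Delta_e$. Adjoin these generators one band at a time, greater minors first. Proposition \ref{key} shows that $\fa_w$ is based. Number the lines from $1$ to $m+n$ and set $\delta=\Delta_1\cdots\Delta_{m+n}$. By Proposition \ref{extremal}, $\fa_w\subseteq J_w$ and $\delta\notin J_w$.

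Suppose that $\fa_w\subseteq J_{w'}$ and $\delta\notin J_{w'}$. Since $\Delta^{w'}_e\notin\fa_w$, we have $\Delta^{w'}_e\le\Delta^w_e$. Since $\Delta^w_e\notin J_{w'}$, we have $\Delta^w_e\le\Delta^{w'}_e$. So $w'=w$ by Lemma \ref{zigzag}. This proves the second claim. Together with Observation \ref{reduced}, it also gives
$$J_w=\{x\in R\mid\delta x\in\fa_w\}.$$

By Lemma \ref{comm}, each $\Delta_e$ commutes modulo $\fa_w$ with every homogeneous element, up to a power of $\bq$. So $\{x\in\bR\mid\delta x\in\fa_w\}$ is an ideal. By Proposition \ref{key}, $\delta b_a$ is congruent modulo $\fa_w$ to a power of $\bq$ times $b_{\theta_1\cdots\theta_{m+n}(a)}$. As the $\theta_e$ are injective, both this ideal and $J_w$ are spanned by the $b_a$ with $a$ outside
$$\Sigma_w=\{a\mid\theta_1\cdots\theta_{m+n}(a)\text{ is defined and lies in }\Sigma(\fa_w)\}.$$
Finally, let $a\in\Sigma_w$ and $N\ge1$. Then $\theta_1^N\cdots\theta_{m+n}^N(Na)=N\theta_1\cdots\theta_{m+n}(a)\in\Sigma(\fa_w)$. So $\delta^Nb_{Na}\notin\fa_w$, and $Na\in\Sigma_w$. \fin

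\section{Rank $t$ prime ideals in $\mnk$.}

We now pass from $\hc$-primes to arbitrary primes. The \textbf{stratum} of $w$ is the set of the primes whose largest graded ideal is $J_w$. Quantum minors are homogeneous, so all these primes have the same rank as $J_w$.

\subsection{Prime ideals in a stratum.}

Set $A_w=R/J_w$. The $\Delta_e$ are nonzero normal elements of this domain. Let $B_w\subseteq T_w$ be the algebra obtained by inverting them, and let $Z_w$ be its centre. By Theorem \ref{based}, $B_w$ has no nonzero graded prime, hence no nonzero proper graded ideal.

By Proposition \ref{key} and Theorem \ref{based}, each $\Theta_e$ maps the basis $(b_a)_{a\in\Sigma_w}$ of $A_w$ into itself, according to $\theta_e$. The basis vectors $\Theta_e\Theta_f(b_a)$ and $\Theta_f\Theta_e(b_a)$ are proportional, hence equal. So the $\Theta_e$ extend to commuting bijections of $B_w$, and we can set $\Theta^g=\prod_e\Theta_e^{g_e}$ for $g\in\Z^\E$. The set
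$$\mathcal{B}_w=\{\Theta^g(b_a)\mid g\in\Z^\E,\ a\in\Sigma_w\}$$
is an increasing union of linearly independent sets, and it is a basis of $B_w$. Whether two pairs $(g,a)$ give the same vector is decided by the maps $\theta_e$. Thus \emph{the set $\mathcal{B}_w$, its weights, its $\Z^\E$-action and its subset spanning $A_w$ do not depend on $q$.}

The element $u^g=\Theta^g(1)$ is a scalar multiple of $\prod_e\Delta_e^{g_e}$. Set $d_g=\sum_eg_ed_e$. For homogeneous $x\in B_w$, the definition of $\Theta_e$ and Lemma \ref{comm} give
\begin{equation}\label{ug}
\Theta^g(x)=q^{d_g(x)}u^gx,\qquad xu^g=q^{2d_g(x)-(\wt u^g,\wt x)}u^gx.
\end{equation}
If $q=1$, the same lemma gives $\{x,u^g\}=\big(2d_g(x)-(\wt u^g,\wt x)\big)u^gx$.

\begin{prop}\label{centre}
Let $L_w=\wt(\Gamma_w)$; this lattice is isomorphic to $\Gamma_w$. The algebra $Z_w$ has a basis $(z_\ell)_{\ell\in L_w}$, where $z_\ell$ has weight $\ell$ and is one of the $u^g$. There is a free action $(\ell,b)\mapsto\ell*b$ of $L_w$ on $\mathcal{B}_w$, independent of $q$, such that $(\ell,\wt b)$ is even and
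\begin{equation}\label{action}
z_\ell\,b=q^{-(\ell,\wt b)/2}\;\ell*b.
\end{equation}
\end{prop}
\preuve Since $B_w$ and $T_w$ have the same skew-field of fractions, $Z_w$ lies in the centre of $T_w$. This centre is spanned by the $t^\eta$ with $\eta\in\Gamma_w$. By Lemma \ref{zigzag}, such an $\eta$ is determined by its weight $\ell$, and $\eta=\sum_eg_e\chi_e$ for some $g\in\Z^\E$, which we choose independently of $q$. So $t^\eta$ is proportional to $z_\ell:=u^g\in B_w$. As $u^g$ is central and $q$ is admissible, $2d_g(b)=(\ell,\wt b)$ for all $b\in\mathcal{B}_w$. Now (\ref{ug}) gives (\ref{action}) with $\ell*b=\Theta^g(b)$. This is the only basis vector proportional to $t^\eta b$, so we have an action. It is free because $\wt(\ell*b)=\ell+\wt b$. \fin

In particular, $Z_w$ is a Laurent polynomial ring, and
\begin{equation}\label{free}
B_w=\bigoplus_bZ_w\,b,
\end{equation}
where $b$ runs over any set of representatives of the $L_w$-orbits. The next statement is a form of the stratification theorem of \cite{GL} and \cite{G2}; we recall the argument.

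\begin{prop}\label{stratum}
For $\fp\in\Spec(Z_w)$, let $P_w(\fp)$ be the preimage in $R$ of $\fp B_w\cap A_w$. Then $P_w$ is a homeomorphism from $\Spec(Z_w)$ onto the stratum of $w$.
\end{prop}
\preuve By Theorem \ref{based}, localization identifies the stratum with $\Spec(B_w)$. Let $\mathfrak{b}$ be an ideal of $B_w$, and let $x\in\mathfrak{b}$ be nonzero, with support $X\subset\Z^\E$. Choose $X'\subseteq X$ minimal such that a translate of $X'$ is the support of a nonzero element of $\mathfrak{b}$, and choose $\mu\in X'$. As $\gamma$ varies, the components of weight $\gamma$ of the elements of $\mathfrak{b}$ supported in $X'-\mu+\gamma$ span a nonzero graded ideal, which must contain $1$. So some $f\in\mathfrak{b}$ supported in $X'-\mu$ has component $1$ in weight $0$. By minimality, $\{f,y\}=0$ for all homogeneous $y$, so that $f\in Z_w$. The support of $x-x_\mu f$ is smaller than $X$. By induction, $\mathfrak{b}$ is generated by $\mathfrak{b}\cap Z_w$.

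In view of (\ref{free}), extension is therefore a bijection from the ideals of $Z_w$ onto those of $B_w$. It respects inclusions and products, and the result follows. \fin

\subsection{Number of rank $t$ strata of each dimension.}

\begin{theo}\label{count}
The number $h_{t,d}$ of strata of dimension $d$ in $\Spec^{[t]}(R)$ is the coefficient of $u^ts^d\frac{x^m}{m!}\frac{y^n}{n!}$ in
$$e^{x+y}\big(1-u(e^x-1)(e^y-1)\big)^{-\frac{s+1}{2}}\big(1-u(e^{-x}-1)(e^{-y}-1)\big)^{-\frac{s-1}{2}}.$$
Equivalently, formula (\ref{main}) holds.
\end{theo}
\preuve By Lemma \ref{zigzag} and Propositions \ref{pipes}, \ref{centre} and \ref{stratum}, we must count the permutations $\tau_w$ which send $t$ columns to rows and have $d$ cycles of even length. A nontrivial cycle of some $\tau_w$ amounts to a cyclic alternating arrangement of $k\ge1$ nonempty sets of rows and $k$ nonempty sets of columns, each set being traversed in decreasing order. It sends $k$ columns to rows. With $u$ marking $k$, the exponential generating function of these cycles is
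$$C(x,y)=\sum_{k\ge1}\frac{u^k}{k}(e^x-1)^k(e^y-1)^k=-\log\big(1-u(e^x-1)(e^y-1)\big).$$
The cycles of even length contribute $\frac12\big(C(x,y)+C(-x,-y)\big)$, and the fixed points contribute $x+y$. The exponential formula gives $\exp\big(x+y+\frac{s+1}{2}C(x,y)+\frac{s-1}{2}C(-x,-y)\big)$, as claimed.

To get (\ref{main}), expand both powers by the binomial series, and use $e^{-x}-1=-e^{-x}(e^x-1)$ and $e^{(1-k)x}(e^x-1)^t=\sum_nc_k(n,t)x^n/n!$. \fin

\begin{rem}\rm
For $s=1$ only the term $k=0$ of (\ref{main}) remains, and it equals $(t!)^2S(m+1,t+1)S(n+1,t+1)$. For $s=0$ we get the number of primitive $\hc$-primes of rank $t$, since the primitive ideals are the primes maximal in their strata (See \cite{GL}). For $m=n=3$ and $t=0,1,2,3$, the polynomials (\ref{main}) are
$$1,\qquad 24+25s,\qquad 45+72s+27s^2,\qquad 12s+18s^2+6s^3.$$
\end{rem}

\subsection{Inclusions between prime ideals of different strata.}

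Fix $w\in W$ and write $A=A_w$. We identify the ideals containing $J_w$ with their images in $A$. A \textbf{cover} is an $\hc$-prime $Q$ which is minimal among those strictly containing $J_w$.

By Proposition \ref{key}, Theorem \ref{based} and Observation \ref{reduced}, \emph{$\Delta_eA$ is the intersection of the primes minimal over it}. These are $\hc$-primes, and they have height one in $A$ by the principal ideal theorem (See \cite{MR}, 4.1.11). So they are exactly the covers containing $\Delta_e$.

For a cover $Q$, set $\ord_Q(g)=\sum_{e\,:\,\Delta_e\in Q}g_e$. We say that $u^g$ is \textbf{regular} at an $\hc$-prime $J'\supseteq J_w$ if $u^gc\in A$ for some homogeneous $c\in A\setminus J'$. By (\ref{ug}), this property is stable under products.

\begin{lem}\label{regular}
\begin{enumerate}
\item If $Q$ is a cover and $\ord_Q(g)>0$, then $u^gA\cap A\subseteq Q$.
\item $u^g$ is regular at $J'$ if and only if $\ord_Q(g)\ge0$ for all covers $Q\subseteq J'$.
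\end{enumerate}
\end{lem}
\preuve 1. If $\Delta_e\notin Q$, then $\Delta_e^{\pm1}$ is regular at $Q$. If $\Delta_e,\Delta_f\in Q$, choose a homogeneous $c\notin Q$ lying in all the other covers which contain $\Delta_e$. Then $\Delta_fc\in\Delta_eA$, so that $\Delta_e^{-1}\Delta_f$ is regular at $Q$. Hence $u^g$ is regular at $Q$ whenever $\ord_Q(g)\ge0$.

If $\ord_Q(g)>0$, we apply this to $\Delta_e^{-1}u^g$, where $\Delta_e\in Q$, and obtain a homogeneous $c\notin Q$ with $u^gc\in Q$. Let $x\in A$ be homogeneous with $u^gx\in A$. Then $(u^gx)c$ is proportional to $x(u^gc)\in Q$, and so $u^gx\in Q$.

2. If $\ord_Q(g)<0$ and both $c$ and $u^gc$ lie in $A$, then $c\in u^{-g}A\cap A\subseteq Q$. So the condition is necessary. We prove that it is sufficient by induction on $\sum_e\max(0,-g_e)$. If this sum is zero, then $u^g\in A$. Otherwise choose $e$ with $g_e<0$. By induction, $x=\Delta_eu^gc\in A$ for some homogeneous $c\notin J'$. By part 1, $x$ lies in every cover $Q\subseteq J'$ which contains $\Delta_e$. Choose a homogeneous $c'\notin J'$ lying in all the other covers which contain $\Delta_e$. Then $xc'\in\Delta_eA$, that is, $u^gcc'\in A$. \fin

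If $u^g$ is a scalar, part 2 applied to $\pm g$ gives $\ord_Q(g)=0$. So $\ord_Q(g)$ depends only on $u^g$. By Lemma \ref{zigzag}, its value for $z_\ell$ is
$$\lambda_Q(\ell)=\frac12\sum_{e\,:\,\Delta^w_e\in Q}(\ell_e-\ell_{e^+}).$$
Proposition \ref{paths} tells us, from the diagram of $Q$, which terms occur in this sum.

\begin{notas}\rm
Suppose that $J_w\subseteq J_{w'}$, and denote by $(z'_\ell)$ the basis of $Z_{w'}$.
\begin{itemize}
\item $Z_{w,w'}$ is the span of the $z_\ell$ such that $\lambda_Q(\ell)\ge0$ for all covers $Q\subseteq J_{w'}$. It is a finitely generated subalgebra of $Z_w$, by Gordan's lemma.
\item $\rho_{w,w'}:Z_{w,w'}\to Z_{w'}$ is the linear map which sends $z_\ell$ to $z'_\ell$ if all these $\lambda_Q(\ell)$ vanish, and to $0$ otherwise.
\end{itemize}
\end{notas}

\begin{lem}\label{residue}
The map $\rho_{w,w'}$ is well defined. Let $\pi:A\to A_{w'}$ be the quotient map. If $z_\ell\in Z_{w,w'}$ and both $x$ and $z_\ell x$ lie in $A$, then $\pi(z_\ell x)=\rho_{w,w'}(z_\ell)\pi(x)$.
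\end{lem}
\preuve If some $\lambda_Q(\ell)$ is positive, this is Lemma \ref{regular}.1. Otherwise there are homogeneous $c,c'\in A\setminus J_{w'}$ with $z_\ell c\in A$ and $z_\ell^{-1}c'\in A$. The product of these two elements is $cc'\notin J_{w'}$, so the fraction $z=\pi(z_\ell c)\pi(c)^{-1}$ is nonzero. It is central, because $(z_\ell c)yc=cy(z_\ell c)$ for $y\in A$ and, when $q=1$, $\{z_\ell c,y\}c=(z_\ell c)\{c,y\}$. The identity $(z_\ell x)c=x(z_\ell c)$ gives $\pi(z_\ell x)=z\pi(x)$.

The set $\{y\in B_{w'}\mid zy\in B_{w'}\}$ is a nonzero graded ideal, so $z\in Z_{w'}$. As $z$ has weight $\ell$, we see that $\ell\in L_{w'}$ and that $z$ is a scalar multiple of $z'_\ell$. Now choose a basis vector $b\notin J_{w'}$ occurring in $c$. By (\ref{action}), $z_\ell b\in A$. By (\ref{action}) for $w$ and for $w'$, both $z\pi(b)$ and $z'_\ell\pi(b)$ are equal to $q^{-(\ell,\wt b)/2}$ times an element of $\mathcal{B}_{w'}$. Hence $z=z'_\ell$. \fin

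By Lemmas \ref{regular} and \ref{residue}, $Z_{w,w'}$ consists of the elements of $Z_w$ which have a homogeneous denominator outside $J_{w'}$, and $\rho_{w,w'}$ is reduction modulo $J_{w'}$. These are the algebra and the homomorphism introduced in \cite{BG}, and the following theorem is the gluing rule conjectured there.

\begin{theo}\label{glue}
Let $\fp\in\Spec(Z_w)$ and $\fp'\in\Spec(Z_{w'})$. Then
$$P_w(\fp)\subseteq P_{w'}(\fp')\iff J_w\subseteq J_{w'}\ \text{ and }\ \rho_{w,w'}(\fp\cap Z_{w,w'})\subseteq\fp'.$$
\end{theo}
\preuve Assume that $P_w(\fp)\subseteq P_{w'}(\fp')$. Taking the largest graded ideals, we get $J_w\subseteq J_{w'}$. Let $f\in\fp\cap Z_{w,w'}$. By Lemma \ref{regular}, there is a homogeneous $c\in A\setminus J_{w'}$ such that $z_\ell c\in A$ for every $z_\ell$ occurring in $f$. Then $fc\in\fp B_w\cap A$, so that $\rho_{w,w'}(f)\pi(c)=\pi(fc)$ lies in the prime $\fp'B_{w'}$. This prime contains no nonzero homogeneous element, and $\rho_{w,w'}(f)$ is central. Hence $\rho_{w,w'}(f)\in\fp'$.

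Conversely, assume the conditions on the right. As $A$ is spanned by a part of $\mathcal{B}_w$, (\ref{free}) shows that $\fp B_w\cap A$ is the sum of the spaces $\fp b\cap A$, each of which depends only on the orbit of $b$. Let $x$ belong to one of them. If all the basis vectors occurring in $x$ lie in $J_{w'}$, then $\pi(x)=0$. Otherwise we may represent the orbit by a vector $b\in A\setminus J_{w'}$, and write $x=fb$ with $f\in\fp$. For each $z_\ell$ occurring in $f$, the vector $\ell*b$ occurs in $x$, so that $z_\ell b\in A$. Thus $f\in Z_{w,w'}$ by Lemma \ref{regular}, and $\pi(x)=\rho_{w,w'}(f)\pi(b)\in\fp'B_{w'}$. \fin

Since $R$ is noetherian, the inclusions between primes determine the topology of $\Spec(R)$ and of each $\Spec^{[t]}(R)$.

\subsection{Comparison of $\Spec^{[t]}(R)$ with the Poisson spectrum.}

\begin{theo}\label{homeo}
Let $v,v'\in\K^*$ be such that $q=v^2$ and $q'=v'^2$ are admissible. Define a graded linear isomorphism $\Phi:R_q\to R_{q'}$ by
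$$\Phi\big(v^{-\nu(\wt a)}b_a\big)=v'^{-\nu(\wt a)}b_a.$$
Then $P\mapsto\Phi(P)$ is an $\hc$-equivariant homeomorphism from $\Spec(R_q)$ onto $\Spec(R_{q'})$. It maps $\Spec^{[t]}(R_q)$ onto $\Spec^{[t]}(R_{q'})$ for every $t$.
\end{theo}
\preuve Fix $w\in W$, and use a tilde for the objects attached to $q'$. By Theorem \ref{based}, $\Phi(J_w)=\tilde J_w$. For $b\in\mathcal{B}_w$ set $b^\circ=v^{-\nu(\wt b)}b$, and do the same with $v'$. Since the set $\mathcal{B}_w$ does not depend on $q$, matching the vectors $b^\circ$ extends $\Phi:A_w\to\tilde A_w$ to a linear isomorphism $B_w\to\tilde B_w$. By (\ref{nu}) and (\ref{action}), we have
$$z_\ell^\circ\,b^\circ=(\ell*b)^\circ$$
on both sides, and the parameter no longer appears in this formula. So $\Phi$ restricts to an algebra isomorphism $Z_w\to\tilde Z_w$, and $\Phi(zx)=\Phi(z)\Phi(x)$ for $z\in Z_w$ and $x\in B_w$. Consequently
$$\Phi(\fp B_w\cap A_w)=\Phi(\fp)\tilde B_w\cap\tilde A_w,$$
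that is, $\Phi(P_w(\fp))=\tilde P_w(\Phi(\fp))$. By Proposition \ref{stratum}, $\Phi$ induces a bijection between the two spectra.

For any subset $X$ of $R_q$, this bijection maps the primes containing $X$ onto the primes containing $\Phi(X)$. So it is a homeomorphism. It is equivariant because $\Phi$ is graded. Finally, each quantum minor is a basis vector $b_a$ with $\nu(\wt a)=0$. So $\Phi([I|\Lambda])=[I|\Lambda]$, and ranks are preserved. \fin

\begin{cor}\label{goodearl}
Assume that $\K$ has characteristic zero, and that $q\in\K^*$ is a square and not a root of unity. Let $V$ be one of the varieties $\mathcal{M}_{m,n}$, $GL_n$, $SL_n$, or the variety of $m\times n$ matrices of rank at most $t$. Then $\Spec(O_q(V))$ is homeomorphic to the Poisson prime spectrum of $O(V)$, by a map which takes the primitive ideals onto the Poisson primitive ideals.
\end{cor}
\preuve For $\mathcal{M}_{m,n}$, take $v'=1$ in Theorem \ref{homeo}. The other spectra are the subspaces of the primes which, respectively, do not contain $\det_q$, contain $\det_q-1$, or contain all minors of size $t+1$. The map $\Phi$ sends these elements to their classical counterparts. On both sides, the primitive ideals are the locally closed points, by the Dixmier--Moeglin equivalence \cite{GL} and its Poisson analogue \cite{G2}. \fin

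\end{document}
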